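\documentclass[11pt]{article}
\usepackage{latexsym,amsfonts,amsmath,amssymb}

\newcommand{\EE}{\mbox{\bf E}\,}
\newcommand{\PP}{\mbox{\bf P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{{\cal C}}
\newcommand{\G}{{\cal G}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\def\sem{\setminus}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\bf Arcs in the Range of Plane Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We couple Brownian excursions with SLE$_4$ curves to prove that the range of a plane Brownian motion contains no quasi-arc, hence no smooth arc and no Lipschitz graph. Every arc in the range has Assouad dimension $2$, and no piece of an SLE$_\kappa$ curve with $\kappa\le 1/5$ lies in it.
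\end{abstract}

\section{Introduction}
In \cite{Bur90}, the percolation dimension of a set is defined as the infimum of the Hausdorff dimensions of the arcs that it contains. For the range of a plane Brownian motion its value is unknown; see \cite[Open problem 2]{MP} and \cite{Shi}. This is one case of a broader question: how regular can an arc in the range be?

Several kinds of arcs are known to occur. The Brownian frontier is an SLE$_{8/3}$-type curve \cite{LSW}. Zhan \cite{Zhan} proved that the path has a loop-erasure, which is an SLE$_2$ curve. Recently Cai \cite{Cai} found SLE$_\kappa$-type curves in the range for all $\kappa\in[2,8/3]$. In the opposite direction, the only result we know is the theorem of Pemantle \cite{Pem} that the range contains no line segment. It leaves open whether the range contains a smooth arc, a Lipschitz graph, or SLE$_\kappa$ curves with arbitrarily small $\kappa$. A positive answer to any of these would show that the percolation dimension is $1$.

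In this paper we answer all three questions in the negative, and we solve the analogue of the percolation dimension problem for Assouad dimension. We do not determine the percolation dimension itself, and we do not decide whether the range contains a rectifiable arc.

An arc that crosses an isolated Brownian strand must pass through its cut points \cite{Bur89,Vir}, and near them it is forced into irregular shapes. The difficulty is that the arc is chosen after the path is seen, and may lie where arbitrarily many strands overlap. We prove that this freedom is of no use: if a conformally invariant class of arcs fails, with positive probability, to cross one strand, then it does not occur in the range at all.

Our proof uses a coupling that resembles the one in \cite{Zhan}. There a function that is harmonic in space and a martingale along an SLE curve is used to couple the curve with a Brownian motion. Given the curve, the Brownian motion is conditioned by that function until it hits the curve, and the full coupling is a weak limit of partial ones. Here the Poisson kernel of SLE$_2$ corresponds to the bounded harmonic martingale of SLE$_4$ \cite{SS}, and the single path to a Poisson cloud of excursions. The resulting coupling controls the paths also after they hit the curve. The cancellation that makes it work is the one behind the isomorphism between loop soups and the Gaussian free field \cite{LeJ}. For curves with height $0$ on one side, closely related couplings are in \cite{QW,ALS}; we need all heights. Our coupling has room for some extra Brownian loops. We use them, in the spirit of \cite{AG}, to improve a critical exponent strictly, and this drives an induction on the height.

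\section{Arcs in the Brownian Range}
Let $B_\C(t)$, $t\ge0$, be a standard complex Brownian motion. An arc is a homeomorphic image of $[0,1]$, and $\gamma[x,y]$ is the subarc of $\gamma$ between $x$ and $y$. For $\theta\in(0,1]$, we say that $\gamma$ satisfies $(T_\theta)$ if there is $C<\infty$ such that
$$\diam\gamma[x,y]\le C|x-y|^\theta,\qquad x,y\in\gamma.$$
The arcs that satisfy $(T_1)$ are the quasi-arcs. They include Lipschitz graphs, regular $C^1$ arcs and bi-Lipschitz images of segments. The Assouad dimension of a set is the infimum of the $d$ such that, for some $C$ and all $r<R$, its subsets of diameter $R$ contain at most $C(R/r)^d$ points with mutual distances at least $r$. Here is our main result.

\begin{Theorem}\label{main}
Almost surely, every arc contained in $B_\C[0,\infty)$ violates $(T_\theta)$ for all $\theta>16/17$, and has Assouad dimension $2$.
\end{Theorem}

Together with Lemma \ref{three} below, it gives the following.

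\begin{Corollary}
Let $0<\kappa\le1/5$. In any coupling of $B_\C$ with a chordal SLE$_\kappa$ curve, almost surely $B_\C[0,\infty)$ contains no conformal image of a subarc of that curve.
\end{Corollary}

We call a Borel class $\CC$ of arcs {\it admissible} if it contains the subarcs of its members, and contains $f(\gamma)$ whenever $\gamma\in\CC$ and $f$ is conformal on a neighborhood of $\gamma$. A {\it $\CC$-curve} is a concatenation of finitely many arcs from $\CC$. Let $E$ be a Brownian excursion from $0$ to $\infty$ in the upper half plane $\HH$. We say that $\CC$ is {\it blocked} if for some $R>1$, with positive probability, the range of $E$ contains no $\CC$-curve joining $\{|z|=1/R\}$ to $\{|z|=R\}$. The existence of a $\CC$-curve with given ends in a closed set is an analytic event, so all events below are measurable after completion.

\begin{Theorem}\label{transfer}
If $\CC$ is admissible and blocked, then almost surely $B_\C[0,\infty)$ contains no arc from $\CC$.
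\end{Theorem}

In the rest of this section we derive Theorem \ref{main} from Theorem \ref{transfer}. We need the following facts from \cite{Vir}. There are increasing times $t(u)$, $u\ge0$, at which the past and the future of $E$ have only the point $E(t(u))$ in common. Let $f_u$ map $\HH$ conformally onto the unbounded component of $\HH\sem E[0,t(u)]$, with $f_u(0)=E(t(u))$ and $f_u'(\infty)=1$. The pieces $f_u^{-1}(E[t(u),t(u+v)])$ that belong to non-overlapping intervals $[u,u+v]$ are independent, and each is distributed as $E[0,t(v)]$. The half-plane capacity of $E[0,t(u)]$ is a stable subordinator of index $1/2$.

\begin{Lemma}\label{trial}
Let $\delta\in(0,1/2)$, and let $F_n\subset\{1\le|z|\le3\}$ be compact sets with $\PP[E\cap F_n=\emptyset]\ge n^{-1+\delta}$ for large $n$. There are $R>1$ and $c>0$ such that the following holds with probability at least $1/2$. Whenever a concatenation of arcs $\gamma_1,\dots,\gamma_m$ in the range of $E$ joins $\{|z|=1/R\}$ to $\{|z|=R\}$, some $\gamma_i$ contains, for infinitely many $n$, a set $\phi_n(\alpha_n)$, where $\phi_n$ is conformal on $\HH$, $|\phi_n'(i)|\ge cn^{-2-2\delta}$, and $\alpha_n$ is an arc in $\HH\sem F_n$ from $\{|z|=1/2\}$ to $\{|z|=4\}$.
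\end{Lemma}
{\bf Proof.} Put $s=n^{-1-\delta}$ and $u_k=1+k/n$. Call $k\in\{0,\dots,n-1\}$ a success if the piece belonging to $[u_k,u_{k+1}]$ avoids $sF_n$ and ends outside $\{|z|\le4s\}$. These $n$ events are independent.

After reaching radius $6s$, the excursion returns to radius $4s$ with probability at most $16/36$. So with probability at least $n^{-1+\delta}/2$ it avoids $sF_n$ until it reaches radius $6s$, and then never returns to radius $4s$. If it has not reached radius $6s$ by time $t(1/n)$, then its capacity at that time is at most $36s^2$, which has probability at most $\exp(-cn^{2\delta})$. So for large $n$ each success has probability at least $n^{-1+\delta}/4$. By the Borel-Cantelli lemma, the number of successes a.s.\ tends to $\infty$ with $n$.

Choose $R$ such that, with probability at least $1/2$, $E[t(1),\infty)\subset\{|z|>1/R\}$ and $E[0,t(2)]\subset\{|z|<R\}$. Suppose that this happens. After deleting loops, the given curve is an arc $\Gamma$ made of finitely many subarcs of the $\gamma_i$. It passes through the points $E(t(u_k))$ in order, and between two consecutive ones it lies in $E[t(u_k),t(u_{k+1})]$. For large $n$ there is a success $k$ for which this part of $\Gamma$ lies in a single $\gamma_i$. Put $\phi_n(z)=f_{u_k}(sz)$. The preimage of this part contains a suitable $\alpha_n$. The hull at time $t(u_k)$ has radius at most $R$, so Koebe's distortion theorem gives $|f_{u_k}'(is)|\ge cs$. Thus $|\phi_n'(i)|\ge cs^2$. $\Box$

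\vskip 3mm
\noindent{\bf Proof of Theorem \ref{main}, given Theorem \ref{transfer}.} The class of arcs satisfying $(T_\theta)$ and the class of arcs of Assouad dimension less than $2$ are admissible, since conformal maps are bi-Lipschitz on compact sets. We show that they are blocked. Write $r_n=|\phi_n'(i)|$. By Koebe's theorem, on any fixed compact subset of $\HH$ the ratio $|\phi_n(z)-\phi_n(w)|/|z-w|$ is comparable to $r_n$, uniformly in $n$.

Let $\theta>16/17$ and $\eps=n^{-(1-2\delta)/8}$. Let $F_n$ be the union of the segments $[1,1+3i/2]$ and $[-1+i,1-\eps+i]$ and the polygonal line with vertices
$$-1,\quad -1+2i,\quad 2+2i,\quad 2+i,\quad 1+\eps+i.$$
There are two gates of width $\eps$, one on each side of $1+i$. A Brownian motion in a quadrant passes between distances $1$ and $\eps$ from the corner, in either direction, with probability of order $\eps^2$. To pass both gates it does so four times. Hence $\PP[E\cap F_n=\emptyset]\ge c\eps^8$, and Lemma \ref{trial} applies. The arc $\alpha_n$ has a subarc in $[-1,2]\times[1,2]$ that runs from the first gate to the second. Its ends are within $2\eps$ of each other, and its diameter is at least $1/2$. If $\gamma_i$ satisfies $(T_\theta)$, then $r_n\le C(\eps r_n)^\theta$ for infinitely many $n$. This forces $(2+2\delta)(1-\theta)\ge\theta(1-2\delta)/8$, which is false for small $\delta$. So the first class is blocked. Countably many values of $\theta$ suffice.

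For the second class, take the upper semicircles of radii $1+j/m$, $0\le j\le m$. Remove from each an end arc of angle $1/m$, alternately on the right and on the left. The excursion avoids the remaining set with positive probability. Let $F_n$ be this set, with $m=m(n)$ tending to $\infty$ so slowly that Lemma \ref{trial} applies with $\delta=1/4$. Then $\alpha_n$ passes within $C/m$ of every point of $\{1\le|z|\le2,\ \pi/4\le\arg z\le3\pi/4\}$. So $\gamma_i$ has a subset of diameter at most $Cr_n$ with at least $cm^2$ points at mutual distances at least $cr_n/m$. Hence its Assouad dimension is $2$. $\Box$

\section{Schramm-Loewner Evolution}
We write $D(z,r)$ for the open disc with center $z$ and radius $r$. We first record the estimate used in the corollary.

\begin{Lemma}\label{three}
Let $\gamma$ be a chordal SLE$_\kappa$ curve in $\HH$ with $\kappa\le1/5$. Almost surely every compact subarc of $\gamma\cap\HH$ satisfies $(T_{17/18})$.
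\end{Lemma}
{\bf Proof.} We use three known results. For $z$ in a compact subset of $\HH$, $\gamma$ meets $D(z,\eps)$ with probability at most $C\eps^{1-\kappa/8}$ \cite{Bef}. For $\kappa\le4$, the reversal of a chordal SLE$_\kappa$ curve is a chordal SLE$_\kappa$ curve \cite{rev}. For $\kappa\le4$, in a simply connected domain containing the unit disc $\D$, an SLE$_\kappa$ curve between two boundary points on $\pa\D$ reaches radius $R$ with probability at most $CR^{-(8/\kappa-1)/2}$ \cite{FL}.

Condition on $\gamma$ up to its first visit to the closure of $D(z,\eps)$, and on $\gamma$ after its last visit. By reversibility the middle part is an SLE$_\kappa$ curve in the remaining domain, which contains $D(z,\eps)$. So the probability that $\gamma$ visits $D(z,\eps)$, leaves $D(z,\eps^{17/18})$ and returns is at most $C\eps^p$, where
$$p=1-\kappa/8+(8/\kappa-1)/36>2.$$
Sum over a grid of $O(\eps^{-2})$ points $z$ and over dyadic $\eps$, and apply the Borel-Cantelli lemma. $\Box$

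\vskip 3mm
Now we introduce the curve used in the coupling. Fix $b\ge0$ and $\eps\in[0,2]$, and put $\rho=-2\eps/\pi$. Let $\eta$ be the chordal SLE$_4(\rho)$ curve in $\HH$ from $0$ to $\infty$ with force point $0^+$. Its Loewner maps satisfy $\pa_tg_t=2/(g_t-\xi_t)$, where
$$d\xi_t=2\,dB(t)+\frac{\rho\,dt}{\xi_t-V_t},\qquad dV_t=\frac{2\,dt}{V_t-\xi_t},$$
and $B$ is a standard real Brownian motion. We refer to \cite{SS,MS,WW} for the following facts. Almost surely $\eta$ is a simple curve that tends to $\infty$, avoids $(-\infty,0)$, and misses any given point other than $0$. It meets $(0,\infty)$ in an unbounded set if $\eps>0$, and not at all if $\eps=0$. We call the components of $\HH\sem\eta$ to the right of $\eta$ {\it low}. Each is a Jordan domain on the sphere, bounded by an arc of $\eta$ and a real interval.

For $0\le t\le\infty$, let $D_t=\HH\sem\eta[0,t]$. Let $G_t$ be its Green function, with singularity $-\ln|z-w|$. Let $H_t$ be the bounded harmonic function on $D_t$ whose boundary values are $b+\pi$ on $(-\infty,0)$ and on the left side of $\eta$, $b$ on the right side of $\eta$, and $b+\eps$ on $(0,\infty)$. Put $\psi_t(z)=-2\Imm\frac1{g_t(z)-\xi_t}$ in the unbounded component of $D_t$, and $\psi_t=0$ elsewhere.

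\begin{Proposition}[\cite{SS,WW}]\label{harm}
For $z\ne w$ in $\HH$, $dH_t(z)=\psi_t(z)\,dB(t)$ and $dG_t(z,w)=-\psi_t(z)\psi_t(w)\,dt$. In particular, $\EE\int_0^\infty\psi_t(z)^2dt\le\pi^2$.
\end{Proposition}

The next bound is a special case of a result in \cite{MW}. We include a short proof.

\begin{Lemma}\label{touch}
If $0<\alpha<(1-\eps/\pi)^2$, then $\PP[\dist(1,\eta)\le r]\le Cr^\alpha$ for $0<r<1$.
\end{Lemma}
{\bf Proof.} Put $\sigma=1-\eps/\pi$. Until $1$ is separated from $\infty$, let
$$x=g_t(1)-\xi_t,\qquad J=\frac{g_t(1)-V_t}{x}\in(0,1],\qquad \Upsilon=\frac{g_t(1)-V_t}{g_t'(1)}.$$
It\^o's formula gives
$$d\ln\Upsilon=-\frac{2J\,dt}{(1-J)x^2},\qquad d\ln J=-\frac{2\sigma\,dt}{(1-J)x^2}+\frac{2\,dB}x.$$
Choose $p\in(0,\sigma)$ with $\alpha<\sigma p$. For $k>0$, the drift of $\Upsilon^{-\alpha}(J^p+k)$ is a positive multiple of
$$J^p\big(\alpha J-\sigma p+p^2(1-J)\big)+k\alpha J.$$
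The expression in parentheses is linear in $J$, and negative at $J=0$ and $J=1$. Since $J\le J^p$, the drift is negative for small $k$, and we get a positive supermartingale. So $\Upsilon$ drops to $4r$ with probability at most $Cr^\alpha$. By Koebe's $1/4$ theorem, $\Upsilon\le4\dist(1,\eta[0,t])$. After the separation, $\dist(1,\eta[0,t])$ no longer changes. $\Box$

\section{Local Martingale for Excursion Clouds}
For a path $\omega$ and a function $W$, let $\ell(W)=\pi\int W(\omega(t))\,dt$. With this factor, the Green function of Brownian motion has the singularity $-\ln|z-w|$.

Let $\mu_{x,y}$ be the Brownian excursion measure in $\HH$ from $x$ to $y$, with mass $|x-y|^{-2}$. For a piecewise constant $\varphi\ge0$ on $\R$ with harmonic extension $H$, put
$$\nu=c_0\iint\varphi(x)\varphi(y)\,\mu_{x,y}\,dx\,dy.$$
We choose $c_0$ so that $\nu[\ell(W)]=\frac12\int WH^2$. The {\it cloud with height $\varphi$} is the Poisson process with intensity $\nu$. We use the same word for the union of the ranges of its excursions, which is closed in $\HH$. Clouds in other simply connected domains are defined by conformal invariance, and clouds in different components of an open set are taken independent. A cloud increases with its height. The cloud with constant height $b$ contains $\lfloor b^2\rfloor$ independent clouds with height $1$.

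Let $\mu$ be the Brownian loop measure in $\HH$ \cite{LW}. Fix a finite measure $\mu'\le\mu/2$. Let $\nu_t$ be the intensity of the cloud in $D_t$ whose height is given by the boundary values of $H_t$. Let $\mu'_t$ be the restriction of $\mu'$ to the loops that avoid $\eta[0,t]$. Let $m_t$ be the restriction of $\mu/2-\mu'$ to the loops that meet $\eta[0,t]$. For a bounded $W\ge0$ with compact support in $\HH$, define
$$\Phi_t(W)=\exp\big(-(\nu_t+\mu'_t)[1-e^{-\ell(W)}]\big),\qquad \Lambda_t(W)=m_t[1-e^{-\ell(W)}].$$
So $\Phi_t$ is the Laplace functional of the paths that remain at time $t$.

\begin{Lemma}\label{mart}
$\Lambda_t(W)$ is continuous and increasing, and $\EE\Lambda_\infty(W)<\infty$. The process
$$\Phi_t(W)+\int_0^t\Phi_s(W)\,d\Lambda_s(W)$$
is a uniformly integrable martingale.
\end{Lemma}
{\bf Proof.} We work in $L^2(\HH)$. Let $u_t=W^{1/2}H_t$ and $v_t=W^{1/2}\psi_t$. Let $A_t$ be the nonnegative Hilbert-Schmidt operator $W^{1/2}G_tW^{1/2}$, and let $R_t=(1+A_t)^{-1}$. By Proposition \ref{harm}, $\EE\int_0^\infty\|v_t\|^2dt<\infty$, and
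$$du=v\,dB,\qquad dA=-v\otimes v\,dt,\qquad dR=Rv\otimes Rv\,dt.$$
The Feynman-Kac formula gives $\nu_t[1-e^{-\ell(W)}]=q_t/2$, where $q_t=\langle u_t,R_tu_t\rangle$. By It\^o's formula,
$$dq=2\langle u,Rv\rangle\,dB+\big(\langle v,Rv\rangle+\langle u,Rv\rangle^2\big)dt.$$
When we exponentiate, the last term cancels against the quadratic variation:
\begin{equation}\label{ito}
d\,e^{-q/2}=-e^{-q/2}\Big(\langle u,Rv\rangle\,dB+\frac12\langle v,Rv\rangle\,dt\Big).
\end{equation}

We now identify the drift. For $k\ge2$, the integral of $\ell(W)^k$ over the loops in $D_t$ is $(k-1)!\tr A_t^k$; see \cite{LeJ}. The loops that meet $\eta[0,t]$ have mean occupation density $\lim_{w\to z}(G_0-G_t)(z,w)=\int_0^t\psi_s(z)^2ds$. So for all $k\ge1$,
$$\mu[\ell(W)^k;\ \mbox{the loop meets }\eta[0,t]]=k!\int_0^t\langle v_s,A_s^{k-1}v_s\rangle\,ds.$$
We sum the exponential series for small multiples of $W$, and continue analytically in the multiple. This gives
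\begin{equation}\label{loops}
\mu[1-e^{-\ell(W)};\ \mbox{the loop meets }\eta[0,t]]=\int_0^t\langle v_s,R_sv_s\rangle\,ds.
\end{equation}
Since $0\le\mu'\le\mu/2$ and $\langle v,Rv\rangle\le\|v\|^2$, the claims on $\Lambda$ follow. By (\ref{ito}) and (\ref{loops}), the drift of $\Phi_t$ is $-\Phi_t\,d\Lambda_t$. The resulting local martingale is bounded by $1+\Lambda_\infty$. $\Box$

\section{Coupling Measures}
Let $X$ be the union of the ranges of a Poisson process with intensity $\nu_0+\mu'$. It consists of the cloud with height $b+\pi$ on $(-\infty,0)$ and $b+\eps$ on $(0,\infty)$, and of finitely many loops. Given $\eta$, take a Poisson process with intensity $\nu_\infty+\mu'_\infty$, and let $Y$ be the union of its ranges with $\eta\cap\HH$. Both sets are closed in $\HH$.

\begin{Proposition}\label{coupling}
There is a coupling in which almost surely $X\subset Y$.
\end{Proposition}
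{\bf Proof.} Fix $M>0$ and closed squares $Q_1,\dots,Q_d\subset\HH$ with disjoint interiors. Give each path independent Poisson numbers of marks with means $M\ell(1_{Q_i})$, $1\le i\le d$. Given $\eta[0,t]$, let $p_t$ be the law of the vector of total mark counts for a Poisson process with intensity $\nu_t+\mu'_t$. For $s\in[0,1]^d$ and $W=M\sum_i(1-s_i)1_{Q_i}$ we have
$$\Phi_t(W)=\sum_np_t(n)s^n,\qquad\Lambda_t(W)=\sum_{k\ne0}(1-s^k)\,m_t(k),$$
where $m_t(k)$ is the $m_t$-measure of the marked loops with count vector $k$. Each $m_t(k)$ increases in $t$, and $\EE\sum_{k\ne0}m_\infty(k)<\infty$. By Lemma \ref{mart},
$$\EE\Phi_\infty(W)-\Phi_0(W)=\EE\sum_{k\ne0}\int_0^\infty(s^k-1)\Phi_t(W)\,dm_t(k).$$
Both sides are generating functions of finite signed measures, so these measures agree. For a bounded increasing function $F$ we get
$$\EE p_\infty[F]-p_0[F]=\EE\sum_{k\ne0}\int_0^\infty p_t[F(\cdot+k)-F]\,dm_t(k)\ge0.$$

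Let $F$ depend only on which counts are nonzero, and let $M\to\infty$. We find that the set of squares in which the paths of $X$ spend positive time is stochastically dominated by the set of squares that meet $Y$. By Strassen's theorem \cite{Str}, there is a coupling in which every $Q_i$ whose interior meets $X$ also meets $Y$.

Now take finer and finer grids that exhaust $\HH$. The closed subsets of $\HH$ form a compact space in the Fell topology. So the laws of $(X,Y)$ under these couplings have a subsequential weak limit. It has the same marginals, and it is supported on $\{X\subset Y\}$. Finally, sample $\eta$ and the two Poisson processes from their conditional laws given $Y$ and $X$. $\Box$

\section{Circuits and Gaps}
We turn to the proof of Theorem \ref{transfer}. Fix an admissible blocked class $\CC$. An {\it obstacle} of a set is a $\CC$-curve contained in it. Subcurves of obstacles are obstacles. Any two points of a connected finite union of obstacles are joined by an obstacle.

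By Baire's theorem, an arc in $B_\C[0,\infty)$ has a subarc in some $B_\C[0,n]$. By scaling, it is therefore enough to refute the following statement, which we assume from now on:
\begin{equation}\label{hyp}
\PP\big[B_\C[0,1]\mbox{ contains an arc from }\CC\big]>0.
\end{equation}

We say that $b\ge0$ is {\it good} if the cloud in $\HH$ with constant height $b$ a.s.\ has the following property: for every compact $K\subset\HH$ and every bounded interval $I\subset\R$, the union of the obstacles that meet $K$ has positive distance from $I$. The height $0$ is good, and so is any height below a good one. Let $b_*$ be the supremum of the good heights.

\begin{Lemma}\label{barrier}
Suppose $b$ is good. In the coupling of Proposition \ref{coupling}, almost surely every obstacle of $X$ that meets a low component is contained in it.
\end{Lemma}
{\bf Proof.} Suppose an obstacle starts in a low component $O$ and leaves it. Its first exit point lies on $\eta\cap\HH$. The finitely many loops of $Y$ avoid $\eta$, so a final part of the obstacle before the exit lies in the cloud of $O$. Map $O$ onto $\HH$ so that the arc of $\eta$ on $\pa O$ goes to $(-1,1)$. Given $\eta$, we obtain a cloud with height $b$ on $(-1,1)$ and $b+\eps$ elsewhere. It contains obstacles that start at one point, stay in a compact set $F\subset\HH\cup(-1,1)$, and come arbitrarily close to a point of $(-1,1)$. We may take $F$ from a fixed countable family.

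The excursions that meet $F$ and have an endpoint outside $(-1,1)$ have finite intensity. If $b>0$, the law of the set of excursions that meet $F$ is therefore absolutely continuous with respect to its law at constant height $b$. So the event has probability zero. If $b=0$, only finitely many excursions meet $F$, and none of them approaches a point of $(-1,1)$. $\Box$

\vskip 3mm
Let $V$ be a Jordan domain with closure in $\HH$, and let $K\subset V$ be compact. A {\it circuit} for $(K,V)$ is a connected finite union of obstacles in $V\sem K$ that separates $K$ from $\pa V$.

\begin{Lemma}\label{circuit}
(a) There is a set of loops in $V$, of finite $\mu$-measure, such that the Poisson process with intensity $\mu/2$ on this set contains a circuit with positive probability. (b) If $V$ is a rectangle, then the cloud with height $1$ contains a circuit with positive probability.
\end{Lemma}
{\bf Proof.} By conformal invariance of $\mu$, we may assume in (a) too that $V$ is a rectangle. Lengthwise crossings of four suitable thin rectangles form a circuit. By the Harris-FKG inequality for Poisson processes \cite{LP}, it suffices to treat one open rectangle $P$ with closure in $V$. We look for an obstacle in $P$ that meets both of its end squares.

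Let $f$ map $\D$ conformally onto $P$, with $f(0)$ inside one end square and $f(1)$ the midpoint of the opposite short side. For small $\delta$, $f$ maps $D(0,\delta)$ and $\D\cap D(1,\delta)$ into the two end squares. Every arc passes very near the center of some rational disc whose closure avoids $0$, and also leaves that disc. So by (\ref{hyp}), after a deterministic similarity, we have a Brownian motion started outside $\D$ whose range up to a finite time contains, with positive probability, an arc from $\CC$ in $D(0,1-\delta/3)$ that joins $D(0,\delta)$ to $D(1,\delta)$.

Call a leg a Brownian path from a uniform point of $\pa D(0,1-\delta/3)$ to its first hit of $\pa D(0,1-\delta/4)$. The successive passages of our Brownian motion from the first circle to the second are, in any finite number, absolutely continuous with respect to independent legs. So for some $k$, the union of $k$ independent legs contains such an arc with positive probability.

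Now apply $f$. Consider an excursion in $\HH$, or a loop in $V$ rooted outside $P$. The law of its first passage between the two image curves is equivalent to that of the image of a leg. Hence the $k$-tuples of loops, or of excursions, whose union contains the required obstacle have positive product measure. These loops have diameters bounded below, so they form a set of finite measure. $\Box$

\begin{Lemma}\label{finite}
We have $b_*<\infty$.
\end{Lemma}
{\bf Proof.} Take $\eps=0$ and $\mu'=0$. Then $\eta$ is an SLE$_4$ curve, whatever $b$ is. Choose a closed rectangle $K$ whose interior meets $\eta$ with probability at least $1/2$, and a larger rectangle $V$. By Lemma \ref{circuit}(b), for large $b$ the set $X$ contains a circuit with probability at least $3/4$. When both events occur, the circuit meets both $\eta$ and the low component. By Lemma \ref{barrier}, such $b$ is not good. $\Box$

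\vskip 3mm
Put $a=b_*+1$. Given $x\in\R$ and $r>0$, we use the coordinates $(s,\vartheta)$ on $\HH$ defined by $z=x+re^{-s+i\vartheta}$. For a constant $L$ chosen below, the half annulus $\{-2<s<L+2\}$ is called a {\it cell}, and $\{0\le s\le L\}$ is its {\it core}. The cell has a {\it gap} if no obstacle in the core joins the two semicircles of the core.

To choose $L$, apply Lemma \ref{barrier} with the good height $b=\max(0,b_*-1/2)$ and with $\eps=a-b$. Then $X$ contains the cloud with constant height $a$. Almost surely, some half disc centered at $1$ lies in a bounded low component, and no obstacle leaves that component. So we can fix $L$ such that, for the cloud with height $a$, a cell has a gap with probability at least $1/2$. By scaling and translation, this holds for every cell.

The next lemma is the only place where we use that $\CC$ is blocked.

\begin{Lemma}\label{gaps}
For every $A>0$ there is $c\in(0,1)$ with the following property. Take a cloud with constant height at most $a$, and $m$ disjoint cells. There are a $\sigma$-algebra $\G$ and a $\G$-measurable set $\cal T$ of cells such that:
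\begin{itemize}
\item[(i)] the part of the cloud outside the cells is $\G$-measurable, and given $\G$, the parts in the different cells are independent;
\item[(ii)] given $\G$, each cell in $\cal T$ has a gap with probability at least $c$;
\item[(iii)] $\PP[|{\cal T}|<m/2]\le e^{-Am}$.
\end{itemize}
\end{Lemma}
{\bf Proof.} Call an excursion {\it small} if it is contained in one of the cells. A {\it passage} is a maximal piece of any other excursion that stays in a cell and meets its part $\{-1\le s\le L+1\}$. At least one end of a passage lies on a boundary semicircle of the cell.

Let $\G$ be generated by the excursions that are not small, with their passages deleted. We retain the ends of the passages that lie on the semicircles, but not the positions of ends on $\R$. By the Markov property and reversibility, given $\G$ the passages are independent. Each is a Brownian excursion in its cell with the given ends, conditioned to meet $\{-1\le s\le L+1\}$; an end on $\R$ is weighted by Lebesgue measure. The small excursions of the different cells form independent Poisson processes, independent of everything else. This proves (i).

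Let $N$ be the total number of passages. The excursions with at least one passage have intensity at most $Cm$. From any point of $\{-1\le s\le L+1\}$, a Brownian motion hits $\R$ before leaving the cell with probability at least some $c_1>0$. So the excursions with at least $l$ passages have intensity at most $Cm(1-c_1)^{l-2}$. Hence $\EE e^{\lambda N}\le e^{Cm}$ for some $\lambda>0$. Let $\cal T$ be the set of cells with at most $k$ passages. For large $k$, (iii) follows from Markov's inequality.

For (ii), fix a cell in $\cal T$, and let $\Delta$ be the part of its core where $1\le\vartheta\le2$. Choose $k$ disjoint channels $\{|\vartheta-\vartheta_i|\le w\}$ in this range of angles. Assign a different channel to each passage that joins the two semicircles. Consider the following events.
\begin{itemize}
\item[1.] The small excursions avoid $\Delta$, and contain no obstacle across the core.
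\item[2.] Each passage that does not join the two semicircles avoids the core.
\item[3.] Within the core, each remaining passage stays in its channel, and contains no obstacle across the core.
\end{itemize}
They are conditionally independent. When all three occur, the cloud in the core is a disjoint union of closed sets, none of which contains a crossing obstacle. So the cell has a gap. It remains to bound their probabilities from below.

The excursions that meet $\Delta$ have bounded intensity and are independent of the others. By the choice of $L$, event 1 has probability bounded below.

For events 2 and 3, the positions of the ends on the semicircles matter only up to a constant factor. Indeed, an excursion from the point $(-2,\vartheta)$ first reaches $\{s=-3/2\}$ at $(-3/2,\vartheta')$ with density comparable to $\sin\vartheta\sin\vartheta'$. The same holds on the other side, and for the reversed path. Neither event depends on these initial and final pieces. So it suffices to get a positive probability for one choice of ends.

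For event 2 this is clear. For event 3, put the ends at the middle of the two ends of the channel. The passage stays in the channel with positive probability, and it is then a Brownian excursion in the channel. Map the channel onto $\HH$, with the two ends going to $0$ and $\infty$ and the center to $i$. The passage becomes $E$. If $w$ is small, the cross sections $\{s=0\}$ and $\{s=L\}$ are mapped into $\{|z|<1/R\}$ and $\{|z|>R\}$, where $R$ comes from the definition of a blocked class. So event 3 has positive probability. $\Box$

\vskip 3mm
In particular, there is $c_2>0$ such that, for constant heights at most $a$ and any $m$ disjoint cells,
\begin{equation}\label{nogap}
\PP[\mbox{none of the $m$ cells has a gap}]\le2e^{-c_2m}.
\end{equation}

\begin{Lemma}\label{anchor}
There are a compact set $K_*\subset\HH$ and a compact interval $I_*\subset(-\infty,0)$ with the following property. With positive probability, the cloud with height $a$ on $(-\infty,0)$ and $0$ on $(0,\infty)$ has obstacles that meet $K_*$ and come arbitrarily close to $I_*$.
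\end{Lemma}
{\bf Proof.} Since $a$ is not good, the cloud with constant height $a$ has this property for some compact $K\subset\HH$ and some compact interval $I$. By (\ref{nogap}), almost surely some large cell surrounding $K\cup I$ has a gap. So for some $R$, the property holds with positive probability with obstacles in $D(0,R)$. The intensity of the excursions that meet $D(0,R)$ and have an endpoint outside $(-M,M)$ tends to $0$ as $M\to\infty$. For large $M$, the property therefore holds for the height $a1_{(-M,M)}$. Now translate by $-M$. $\Box$

\section{Induction on the Height}
By Lemmas \ref{barrier} and \ref{touch}, obstacles at a height slightly above a good one reach a boundary point with an exponent that is almost $1$. The loops in the coupling let us gain a fixed amount on this exponent.

\begin{Proposition}\label{gain}
There is $c_*\in(0,1)$ with the following property. Let $b\ge b_*-1$ be good, let $0<\eps\le1$, and let $0<\alpha<(1-\eps/\pi)^2$. For every compact $K\subset\HH$ there is $C<\infty$ such that, for $0<r<1$, the cloud with constant height $b+\eps$ has an obstacle meeting both $K$ and $D(1,r)$ with probability at most $Cr^{\alpha+c_*}$.
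\end{Proposition}
{\bf Proof.} Let $\Xi$ be this cloud. Its height is at most $a$. Use the coordinates $z=1+r_0e^{-s+i\vartheta}$ with $r_0=\dist(1,K)$, so that $K\subset\{s\le0\}$. Put $T=L+10$. It suffices to treat $r=r_0e^{-(n+1)T}$ with $n$ large. For $1\le j\le n$, let cell $j$ be $\{jT-2<s<jT+L+2\}$. Apply Lemma \ref{gaps} to these cells with $A=2T$, and let $\G$, $\cal T$ and $c$ be as given there.

\vskip 2mm
{\it Step 1. Obstacles rarely stay close to $\R$.} The two {\it zones} of $j$ are $\{jT-4\le s\le jT-3\}$ and $\{jT+L+3\le s\le jT+L+4\}$. For small $h>0$, call a zone {\it flat} if it contains an obstacle of $\Xi$ that joins its two semicircles and lies in $\{\vartheta<h\}$ or in $\{\vartheta>\pi-h\}$. This event is $\G$-measurable.

Along each of the two real sides of a zone we can place $k(h)$ disjoint small cells, contained in the zone, whose cores must all be crossed by such an obstacle on that side. Here $k(h)\to\infty$ as $h\to0$. We apply (\ref{nogap}) to these small cells and sum over the choices of indices, zones and sides. The probability that at least $n/4$ indices have a flat zone is then at most $2\cdot8^ne^{-c_2k(h)n/4}$. Fix $h$ so that this is at most $2e^{-2Tn}$.

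Call $j$ {\it usable} if cell $j$ is in $\cal T$ and neither of its zones is flat. The number $U$ of usable indices is $\G$-measurable, and
\begin{equation}\label{usable}
\PP[U<n/4]\le3e^{-2Tn}\le Cr^2.
\end{equation}

\vskip 2mm
{\it Step 2. Adding loops.} Put
$$K_j=\{jT-4\le s\le jT+L+4,\ h\le\vartheta\le\pi-h\},$$
$$V_j=\{jT-5<s<jT+L+5,\ h/2<\vartheta<\pi-h/2\}.$$
The $V_j$ are disjoint, and they are dilations of each other about $1$. In each $V_j$, add to $\Xi$ an independent Poisson process of loops as in Lemma \ref{circuit}(a). These contain circuits for $(K_j,V_j)$ independently, with a common probability $q>0$. The constants $c$, $h$ and $q$ do not depend on $b$, $\eps$, $\alpha$ or $K$. Let $\cal A$ be the event that the union of $\Xi$ and the loops has an obstacle meeting both $K$ and $D(1,r)$.

For $J=\{j_1<\dots<j_k\}$, let $O_J$ be the event that $\Xi$ has obstacles $\Gamma_0,\dots,\Gamma_k$ as follows.
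\begin{itemize}
\item $\Gamma_0$ joins $K$ to $\{s=j_1T-3\}$ within $\{s\le j_1T-3\}$.
\item For $0<i<k$, $\Gamma_i$ joins $\{s=j_iT+L+3\}$ to $\{s=j_{i+1}T-3\}$, and stays between them.
\item $\Gamma_k$ joins $\{s=j_kT+L+3\}$ to $D(1,r)$ within $\{s\ge j_kT+L+3\}$.
\end{itemize}
Let $O_\emptyset$ be the event in the statement of the proposition.

If $j\notin J$, then $O_J$ implies both that $O_{J\cup\{j\}}$ occurs and that cell $j$ has no gap. The first of these events does not involve cell $j$, so the two are independent given $\G$. For usable $j$ we get $\PP[O_J|\G]\le(1-c)\PP[O_{J\cup\{j\}}|\G]$. Hence, for any set $J$ of usable indices,
$$\PP[O_J|\G]\ge(1-c)^{-|J|}\,\PP[O_\emptyset|\G].$$

Now let $J$ be the set of usable $j$ for which the added loops contain a circuit for $(K_j,V_j)$. On $O_J$, each of $\Gamma_{i-1}$ and $\Gamma_i$ crosses a zone of $j_i$. That zone is not flat, so the obstacle meets $K_{j_i}$. It also has a point outside $V_{j_i}$, so it meets the circuit. Thus $O_J$ implies $\cal A$. Averaging over the loops, and putting $\lambda=1+qc/(1-c)>1$, we obtain from (\ref{usable})
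\begin{equation}\label{lower}
\PP[{\cal A}]\ge\EE\big[\lambda^U\,\PP[O_\emptyset|\G]\big]\ge\lambda^{n/4}\big(\PP[O_\emptyset]-Cr^2\big).
\end{equation}

\vskip 2mm
{\it Step 3. The coupling.} Let $V_0$ be a rectangle with closure in $\HH$ that contains $K_0=K\cup K_*$. Let $\mu'$ be the restriction of $\mu/2$ to the union of the sets of loops given by Lemma \ref{circuit}(a) for $(K_j,V_j)$, $0\le j\le n$. Let $X$ and $\eta$ be coupled as in Proposition \ref{coupling}. Consider the following three increasing events.
\begin{itemize}
\item $X$ has an obstacle meeting $K$ and $D(1,r)$.
\item $X$ has obstacles that meet $K_*$ and come arbitrarily close to $I_*$.
\item $X$ contains a circuit for $(K_0,V_0)$.
\end{itemize}
Since $b+\pi\ge a\ge b+\eps$, the first has probability at least $\PP[{\cal A}]$. By Lemmas \ref{anchor} and \ref{circuit}, the other two have probabilities bounded below, independently of $n$. By the Harris-FKG inequality, all three occur with probability at least $c'\PP[{\cal A}]$, where $c'>0$ does not depend on $n$.

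Suppose that they do occur, and that $r$ is so small that $D(1,r)$ misses the closure of $V_0$. The obstacles in the first two events then meet the circuit, provided that those in the second come close enough to $I_*$. So $X$ has obstacles that meet $D(1,r)$ and come arbitrarily close to $I_*$. Since $\eta$ has positive distance from $I_*$, one of them has a point to the left of $\eta$. By Lemma \ref{barrier}, it meets no low component. But if $\eta$ avoided $D(1,r)$, then $D(1,r)\cap\HH$ would lie in a low component. Hence $\dist(1,\eta)\le r$.

Lemma \ref{touch} now gives $\PP[{\cal A}]\le Cr^\alpha$. By (\ref{lower}), $\PP[O_\emptyset]\le Cr^\alpha\lambda^{-n/4}+Cr^2$. So we may take $c_*=\min\{1/2,\ \ln\lambda/(4T)\}$. $\Box$

\vskip 3mm
\noindent{\bf Proof of Theorem \ref{transfer}.} Choose $\eps\in(0,1]$ and $\alpha<(1-\eps/\pi)^2$ with $\alpha+c_*>1$. Choose a good $b$ with $b+\eps>b_*$. Let $K\subset\HH$ be compact, and let $I$ be a bounded interval. The $r/2$-neighborhood of $I$ is covered by $O(1/r)$ discs $D(x,r)$ with $x$ in a fixed bounded interval. The translates $K+1-x$ all lie in one compact subset of $\HH$.

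By Proposition \ref{gain} and translation invariance, the probability that the cloud with height $b+\eps$ has an obstacle meeting both $K$ and that neighborhood is $O(r^{\alpha+c_*-1})$. This tends to $0$ with $r$. So $b+\eps$ is good, which contradicts the definition of $b_*$. Therefore (\ref{hyp}) is false. $\Box$

\section{Some Remarks}
\begin{itemize}
\item The rectifiable arcs form an admissible class, and so do the arcs of Hausdorff dimension at most $d$. So if the range contains a rectifiable arc with positive probability, then almost surely $E$ contains a rectifiable curve across every annulus $\{1/R\le|z|\le R\}$. The same holds for dimension at most $d$. A lower bound for the percolation dimension therefore only needs to be proved for curves that cross a single excursion.
\item We used (\ref{hyp}) only to find finitely many legs whose union contains an arc from $\CC$. The same proof shows that Theorems \ref{main} and \ref{transfer} hold for the union of finitely many independent Brownian motions.
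\item We do not expect the constants $16/17$ and $1/5$ to be optimal. In view of \cite{Zhan,Cai}, the infimum of the $\kappa$ for which an SLE$_\kappa$ arc can be coupled to lie in the range belongs to $[1/5,2]$. We do not know its value.
\end{itemize}

\end{document}
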